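\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Sw}{\mathcal{S}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\pf}{\noindent\textbf{Proof:} }

\begin{document}
\title[Ricci flow of polyhedral three-manifolds]{Local-in-space estimates for expanding solitons and the Ricci flow of polyhedral three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}
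We prove that every closed three-manifold glued from Euclidean tetrahedra is the initial value of a smooth Ricci flow. No condition is imposed on the dihedral angles, so the curvature need not be bounded below in any sense. The main step is the construction of an expanding soliton coming out of an arbitrary polyhedral cone. It rests on a local-in-space estimate near the initial time which remains valid across the edges.

\section{Introduction}

Let $M$ be a closed triangulated three-manifold whose simplices are Euclidean, and let $g_P$ be the resulting polyhedral metric. We study the Cauchy problem for the Ricci flow,
\begin{equation}\label{rf}
\partial_tg=-2\Ric(g)\quad\text{in }M\times(0,T],\qquad g|_{t=0}=g_P .
\end{equation}
The metric $g_P$ is flat off the $1$-skeleton $K$. Around an edge $e$ the dihedral angles add up to some number $2\pi\beta_e>0$. Near a vertex, $g_P$ is the cone over a spherical polyhedral metric on $S^2$. In local coordinates the equation is invariant under the scaling
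\begin{equation}\label{scaling}
g_{ij}(x,t)\to g_{ij}(\lambda x,\lambda^2t),\qquad\lambda>0 .
\end{equation}
Near each point of $K$ the metric $g_P$ is itself invariant. The initial data are therefore critical, and they are not small. Our main result is as follows.

\begin{theorem}\label{main}
Let $(M,g_P)$ be a closed polyhedral three-manifold with arbitrary angles. There are $T,C>0$, a smooth Ricci flow $g(t)$, $0<t\le T$, on $M$, and diffeomorphisms $\Psi_t$ of $M$ such that:

\noindent i) $|\Rm|\le C/t$, and the injectivity radius of $g(t)$ is at least $\sqrt t/C$;

\noindent ii) $C^{-1}g_P\le\Psi_t^*g(t)\le Cg_P$, and the distance functions of $\Psi_t^*g(t)$ converge uniformly to that of $g_P$ as $t\to0$;

\noindent iii) for some smooth embedding $\Psi_0:M\setminus K\to M$, the metrics $\Psi_0^*g(t)$ converge to $g_P$ smoothly on compact sets.
\end{theorem}

For polyhedral surfaces the corresponding statement is known for all angles, see \cite{Ra,TY}. In dimension three it was known when all $\beta_e\le1$, by the work of Simon \cite{Si2} and of Lebedeva, Matveev, Petrunin and Shevchishin \cite{LMPS}. It was also known when $g_P$ is bi-Lipschitz close to a smooth metric \cite{Si1,KL}. Flows out of isolated conical points and out of conical edges have been constructed under curvature sign conditions \cite{GS,La,CLL} and in the K\"ahler setting \cite{CHL}. An edge with $\beta_e>1$ carries a negative Dirac mass of curvature. To our knowledge the existence of the flow in the presence of such edges has been open outside the perturbative range.

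The flow near a vertex should be invariant under (\ref{scaling}) up to diffeomorphisms. It should thus be generated by an expanding soliton, that is, a solution of
\begin{equation}\label{sol}
\EE(g,X):=-2\Ric(g)-g+\Lie_Xg=0 .
\end{equation}

\begin{theorem}\label{cone}
Let $c$ be the cone over any spherical polyhedral metric on $S^2$, written on $\R^3$ as in Section 2. Then (\ref{sol}) has a smooth solution on $\R^3$ such that $g$ has bounded curvature and is uniformly equivalent to $c$, and $g(x/\sqrt t)\to c$ smoothly off the edges as $t\to0$. Along each edge, $g$ approaches the product of a line with a two-dimensional soliton faster than any power of $|x|$.
\end{theorem}

Solitons coming out of positively curved cones were constructed by Schulze and Simon \cite{SS} and Deruelle \cite{De}. Bamler and Chen \cite{BC} used degree theory to treat smooth cones over $S^3/\Gamma$ with nonnegative scalar curvature. In Theorem \ref{cone} the curvature has no sign and does not decay at infinity. We make no claim of uniqueness in either theorem.

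\smallskip
The proof follows the strategy by which Jia and \v Sver\'ak \cite{JS} obtained large self-similar solutions of the Navier--Stokes equations. Their observation is that a self-similar profile near infinity is the solution near $t=0$. A local-in-space estimate near the initial time therefore gives an a priori estimate at infinity, and this makes a degree argument possible. For smooth data the Ricci flow has such an estimate, namely Perelman's pseudolocality theorem \cite{Pe}. It cannot be applied at an edge. We prove instead the following principle for self-similar flows (Theorem \ref{local}).

\medskip
\noindent{\bf (L)} {\sl Away from the vertex, the flow follows the local model of the initial data for a definite time and to infinite order in $t$, whatever happens at the vertex.}

\medskip
\noindent
The proof alternates pseudolocality with a weighted form of Kotschwar's energy method \cite{Ko}.

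Two further estimates control the compact part of the soliton. A maximum principle bounds its curvature. A minimal sphere in a conformal metric bounds its diameter. The second argument combines the Gauss--Bonnet computation of \cite{Ha2,CM} with a weight in the spirit of width inequalities such as \cite{Gr}. Since (\ref{sol}) is invariant under diffeomorphisms, the Leray--Schauder theorem does not apply directly. We use local DeTurck gauges as in \cite{De,BC}, and count solutions modulo two by real analyticity, an idea going back to Dancer \cite{Da}.

\smallskip
Section 2 constructs approximate solutions and Section 3 proves (L). Section 4 contains the remaining a priori estimates. Theorems \ref{cone} and \ref{main} are proved in Sections 5 and 6.

\smallskip
\noindent\textbf{Notation:} Tensors on $\R^3$ are identified with their Cartesian components. We write $\delta$ for the Euclidean metric, $r=|x|$, and $\partial$ for Cartesian derivatives. The symbols $\nabla,\Gamma,\Rm,\Ric$ and the scalar curvature $R$ refer to $g$, and their barred versions to $\bar g$. We put $\Delta_X=\Delta+X\cdot\nabla$, and $A*B$ stands for a contraction. $C_b^\infty$ is the space of functions with all derivatives bounded, and $\Sw$ is the Schwartz space. We write $f=O(r^{-\infty})$ if $|f|\le C(N)r^{-N}$ for every $N$. In Sections 3 and 4 all constants depend only on the cone and on the indices displayed, never on the solution.

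\section{Approximate self-similar solutions}

Near a cone point, a spherical polyhedral metric has the form $d\phi^2+\beta^2\sin^2\phi\,d\theta^2$. Map the link diffeomorphically to the unit sphere so that $(\phi,\theta)$ become polar coordinates near each cone point, and extend the map homogeneously. The cone becomes a metric $c$ on $\R^3$ with $0$-homogeneous components. It is uniformly equivalent to $\delta$, and is smooth and flat off finitely many rays. In cylindrical coordinates about the $j$-th ray,
\begin{equation}\label{edge}
c=dz^2+d\varrho^2+\beta_j^2\varrho^2d\theta^2\qquad\text{on }U_j=\{\varrho<2\kappa z\},
\end{equation}
where $\kappa>0$ is small and the $U_j$ are disjoint.

Set $c_s=(1-s)\delta+sc$. Fix a bounded open interval $I\supset[0,1]$ on whose closure $c_s$ is uniformly positive. Then $c_s$ also has the form (\ref{edge}), with $\beta_j(s)^2=1-s+s\beta_j^2$.

The model for an edge is the product of a line with a known two-dimensional soliton, see \cite{Ra}. For $\beta>0$ define $w(\varrho)>0$ by
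\[
(w-1)e^{w}=(\beta^{-1}-1)\,e^{1/\beta}e^{-\varrho^2/4},
\]
so that $w(0)=1/\beta$ and $ww'=-\varrho(w-1)/2$. Put
\begin{equation}\label{model}
g_\beta=dz^2+w^{-2}d\varrho^2+\beta^2\varrho^2d\theta^2,\qquad X_\beta=\tfrac12z\partial_z+\tfrac12\varrho w\,\partial_\varrho .
\end{equation}
These are smooth across the axis, since $w$ is analytic in $(\beta,\varrho^2)$. The Gauss curvature of the second factor is $(w-1)/2$, and on that factor $\Lie_{X_\beta}g_\beta=wg_\beta$. Hence $\EE(g_\beta,X_\beta)=0$. The function $w-1$ and its derivatives have Gaussian decay in $\varrho$.

\begin{lemma}{\rm (Approximate solutions)}\label{approx}
There are smooth metrics $\bar g_s$, uniformly equivalent to $\delta$, and vector fields $\bar X_s=x/2+\bar Z_s$, $s\in I$, with the following properties.

\noindent i) The maps $s\mapsto\bar g_s,\bar Z_s\in C_b^\infty$ and $s\mapsto e_s:=\EE(\bar g_s,\bar X_s)\in\Sw$ extend to bounded holomorphic maps on a complex neighborhood of $I$.

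\noindent ii) $(\bar g_0,\bar X_0)=(\delta,x/2)$.

\noindent iii) On $\{\varrho\le\kappa z,\ r\ge2\}\subset U_j$ the pair $(\bar g_1,\bar X_1)$ equals $(g_{\beta_j},X_{\beta_j})$. Outside any conical neighborhood of the rays it differs from $(c,x/2)$ by $O(r^{-\infty})$, with all derivatives.
\end{lemma}

\pf Off the rays, let $c_s+\sum_{k\ge1}t^kc_{s,k}$ be the formal power series solution of the Ricci flow starting at $c_s$. The coefficient $c_{s,k}$ is homogeneous of degree $-2k$. It is rational in $s$, with poles only where $\det c_s=0$. It vanishes where $c_s$ is flat, in particular on each $U_j$, and everywhere if $s=0$ or $s=1$.

Let $\chi$ be a cutoff equal to $1$ on $\{r\le1\}$ and to $0$ on $\{r\ge2\}$. Form the Borel sum
\[
b_s=\sum_{k\ge1}\big(1-\chi(x/\lambda_k)\big)c_{s,k}.
\]
If the $\lambda_k$ are large and increase fast enough, $b_s$ is uniformly small and has the asymptotic expansion $\sum c_{s,k}$, with all derivatives and uniformly for complex $s$ near $I$. Since $\EE(g,x/2)=-2\Ric(g)+\frac12x\cdot\partial g$, it follows that $\EE(c_s+b_s,x/2)=O(r^{-\infty})$ with all derivatives.

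Let $\zeta_j$ be a $0$-homogeneous cutoff supported in $U_j$ and equal to $1$ on $\{\varrho\le\kappa z\}$. Define
\begin{align*}
\bar g_s&=\chi\delta+(1-\chi)\Big(c_s+b_s+\sum_j\zeta_j(g_{\beta_j(s)}-c_s)\Big),\\
\bar Z_s&=(1-\chi)\sum_j\zeta_j\,(X_{\beta_j(s)}-x/2).
\end{align*}
On $\{\varrho\le\kappa z,\ r\ge2\}$ this is an exact solution. Elsewhere the terms containing $\zeta_j$ have Gaussian decay in $r$. All the assertions follow. \qed

\begin{definition}
An \emph{expander over} $s\in I$ is a smooth solution $(g,X)$ of (\ref{sol}) on $\R^3$ with $g-\bar g_s\in\Sw$ and $X-\bar X_s\in\Sw$. The set of triples $(s,g,X)$ is given the topology of $I\times\Sw\times\Sw$. Two expanders over $s$ are \emph{equivalent} if they are related by an element of the group $\GG$ of diffeomorphisms $\vartheta$ with $\vartheta-\id\in\Sw$.
\end{definition}

An expander is complete and has bounded curvature. If $\varphi_\tau$ is the flow of $X$, then
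\begin{equation}\label{flow}
g(t)=t\,\varphi_{-\log t}^*\,g,\qquad t>0,
\end{equation}
is a Ricci flow. Fix $L_1\ge1$ such that $\bar X_s\cdot\partial r\ge r/3$ for $r\ge L_1$ and all $s\in I$. We will often integrate along $X$ from infinity.

\begin{lemma}\label{ode}
Suppose that on $\{r\ge L\}$, $L\ge 1$, we have $X\cdot\partial r\ge r/3$ and $|X\cdot\partial u|\le C_0|u|+f$, where $u$ and $f$ decay faster than every power of $r$. Then $u=O(r^{-\infty})$ with constants depending only on $C_0$ and on those for $f$. If $f=0$, then $u=0$.
\end{lemma}

\pf By Gronwall's inequality,
\[
|u(x)|\le e^{C_0\tau}|u(\varphi_\tau x)|+\int_0^\tau e^{C_0\sigma}f(\varphi_\sigma x)\,d\sigma .
\]
Use $|\varphi_\tau x|\ge e^{\tau/3}|x|$ and let $\tau\to\infty$. \qed

\begin{lemma}\label{normal}
Every expander over $s$ is equivalent to a \emph{normalized} one, for which $X=\bar X_s$ on $\{r\ge L_1\}$.
\end{lemma}

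\pf Let $\bar\varphi_\tau$ be the flow of $\bar X_s$, and put $\vartheta_\tau=\varphi_{-\tau}\circ\bar\varphi_\tau$. Then $\partial_\tau\vartheta_\tau=d\varphi_{-\tau}\big((\bar X_s-X)\circ\bar\varphi_\tau\big)$. The derivatives of both flows grow at most exponentially in $\tau$, while $\bar X_s-X\in\Sw$. So on $\{r\ge L_1\}$ the maps $\vartheta_\tau$ converge to a map $\vartheta$ which sends $\bar X_s$ to $X$, and $\vartheta-\id$ decays rapidly with all derivatives. Cutting off $\vartheta-\id$ inside a large ball gives an element of $\GG$. We may thus assume $X=\bar X_s$ on $\{r\ge L\}$ for some $L\ge L_1$.

Now $\vartheta_\tau$ is the identity on $\{r\ge L\}$, so $\vartheta_\tau\in\GG$. Moreover $\vartheta_\tau^*X=\bar\varphi_\tau^*X$ equals $\bar X_s$ on $\bar\varphi_{-\tau}(\{r\ge L\})$. For large $\tau$ this set contains $\{r\ge L_1\}$. \qed

\section{Local-in-space estimates near the initial time}

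By definition an expander approaches $\bar g_s$ at infinity, but at a rate and from a radius on which could depend on the solution. We show that they do not.

\begin{theorem}{\rm (Local-in-space estimate)}\label{local}
There is $L_0$ such that every normalized expander, over any $s\in I$, satisfies
\begin{equation}\label{decay}
|\partial^k(g-\bar g_s)|\le C(k,N)\,r^{-N}\quad\text{for }r\ge L_0\text{ and all }k,N .
\end{equation}
\end{theorem}

\noindent\textbf{Remarks:} This says that $g(x/\sqrt t)-\bar g_s(x/\sqrt t)=O(t^\infty)$ for $|x|=1$ and $t\le L_0^{-2}$, which is (L). No stability of the edge model is needed. A perturbation grows at most like a power of $t$, and the errors vanish to infinite order.

We use pseudolocality in the form proved by Lu \cite[Theorem 2]{Lu}. For each $v_0>0$ there is $\epsilon_0>0$ with the following property. Let a complete Ricci flow with bounded curvature be given on $[0,(\epsilon_0r_0)^2]$. Suppose that initially $|\Rm|\le r_0^{-2}$ on $B(x_0,r_0)$ and that this ball has volume at least $v_0r_0^3$. Then $|\Rm|(x_0,t)\le(\epsilon_0r_0)^{-2}$ on the whole time interval.

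\smallskip
\pf We drop the index $s$ and put $h=g-\bar g$. Consider the condition
\begin{equation}\tag{$H_L$}
\tfrac12\bar g\le g\le2\bar g,\qquad|\partial h|+|\partial^2h|\le1\qquad\text{on }\{r\ge L\}.
\end{equation}
We claim that there is $\sigma>0$ such that, for $L$ larger than a fixed constant, $(H_L)$ implies the bounds (\ref{decay}) on $\{r\ge(1-\sigma)L\}$, with constants independent of $L$. These bounds imply $(H_{(1-\sigma)L})$ if $L$ exceeds another fixed constant. Each expander satisfies $(H_L)$ for some $L$, so the theorem follows from the claim by iteration.

\smallskip
\emph{Step 1: bounded geometry on a larger region.} Apply pseudolocality to the flow (\ref{flow}), starting at $t=1$, at every point with $r\ge L+1$. This gives $\tau_0>0$ such that the curvature is bounded on $\{r\ge L+1\}\times[1,e^{\tau_0}]$. By Shi's local estimates \cite{Sh}, all its covariant derivatives are bounded on $\{r\ge L+2\}$ at $t=e^{\tau_0}$.

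Choose $\sigma\in(0,1/4)$ with $(1-2\sigma)e^{\tau_0/3}>1$. For large $L$ the map $\varphi_{\tau_0}$ sends $\Omega=\{r\ge(1-2\sigma)L\}$ into $\{r\ge L+2\}$, and $X=\bar X$ on $\Omega$. We claim that
\begin{equation}\label{bg}
|\nabla^j\Rm|\le C(j),\qquad C^{-1}\delta\le g\le C\delta,\qquad|\partial g|\le C\qquad\text{on }\Omega .
\end{equation}
The first bound follows from (\ref{flow}). The second follows by integrating $\Lie_Xg=g+2\Ric$ along $X$ for time $\tau_0$. Differentiating this equation and using $\partial\Ric=\nabla\Ric+\Gamma*\Ric$ gives $|X\cdot\partial(\partial g)|\le C(1+|\partial g|)$, and so the third bound.

\smallskip
\emph{Step 2: a weighted energy estimate.} Following \cite{Ko}, put $A=\Gamma-\bar\Gamma$ and $S=\Rm-\overline{\Rm}$, with curvature taken as a $(1,3)$-tensor. The variation formulas for $\Gamma$ and $\Rm$, applied to $\Lie_Xg=g+2\Ric$, give
\[
\Lie_X\Gamma=g^{-1}*\nabla\Ric,\qquad\Delta\Rm+\Lie_X\Rm=g^{-1}*\Rm*\Rm .
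\]
The same identities hold for $\bar g$ up to errors bounded by $C\varepsilon$, where $\varepsilon=|e|+|\partial e|+|\partial^2e|$. Subtracting, we find on $\Omega$
\begin{align*}
|\Lie_Xh|&\le C(|h|+|S|+\varepsilon),\\
|\Lie_XA|&\le C(|h|+|A|+|\nabla S|+\varepsilon),\\
|\Delta S+\Lie_XS+\dv U|&\le C(|h|+|A|+|S|+\varepsilon).
\end{align*}
Here $U^a=g^{ab}\nabla_b\overline{\Rm}-\bar g^{ab}\bar\nabla_b\overline{\Rm}$, so that $|U|\le C(|h|+|A|)$. Let $E=|h|^2+|A|^2+|S|^2$, with norms taken in $g$. Since $\Lie_Xg$ is bounded,
\begin{equation}\label{XE}
X\cdot\nabla E\ge-2\langle\Delta S+\dv U,S\rangle-|\nabla S|^2-C(E+\varepsilon^2).
\end{equation}

Put $L'=(1-\sigma)L$. Given $N$, define a weight by
\[
\mu=e^{r-L'}\ \ (r\le L'),\qquad\mu=\exp\int_{L'}^r\min\{1,N/\rho\}\,d\rho\ \ (r\ge L').
\]
Then $|\nabla\mu|\le C\mu$ and $X\cdot\nabla\mu\ge\frac13\min\{r,N\}\mu$ on $\Omega$. For $r\ge L'$ the weight is comparable to $(r/L')^N$, with constants depending only on $N$. Let $\eta(r)$ increase from $0$ to $1$ on $[(1-2\sigma)L,(1-2\sigma)L+1]$.

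Multiply (\ref{XE}) by $\eta^2\mu$ and integrate by parts, which is allowed because $h\in\Sw$. Since $\dv X$ is bounded and $X\cdot\nabla\eta\ge0$, the left side is
\[
-\int E\dv(\eta^2\mu X)\le-\int\eta^2\mu E\big(\tfrac13\min\{r,N\}-C\big).
\]
On the right, the term $\int\eta^2\mu|\nabla S|^2$ remains with a positive sign and absorbs the cross terms. So the right side is at least
\[
-C\int\eta^2\mu(E+\varepsilon^2)-C\int\mu|\nabla\eta|^2|S|^2 .
\]
The constants $C$ do not depend on $N$ or $L$. If $N$ and $L$ exceed a fixed number, we obtain
\[
\int\eta^2\mu E\le C\int\eta^2\mu\,\varepsilon^2+CL^2e^{-\sigma L}\le C(N)L^{-N},
\]
because $e$ is bounded in $\Sw$. Therefore
\begin{equation}\label{L2}
\int_{r\ge L'}E\,r^N\le C(N)\quad\text{for all }N .
\end{equation}

\smallskip
\emph{Step 3: pointwise estimates.} We work on $\{r\ge L'\}$. Suppose $u$ has a uniform Lipschitz bound and $u=u_0+\dv u_1$, where $|u_0|^2$ and $|u_1|^2$ satisfy bounds of the form (\ref{L2}). Testing against a bump function of radius $r^{-N}$ next to a given point shows that $u=O(r^{-\infty})$.

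By (\ref{bg}), the tensors $h$ and $S_j=\nabla^j\Rm-\bar\nabla^j\overline{\Rm}$ have uniform Lipschitz bounds. Also $S_0=S$ and $S_{j+1}=\bar\nabla S_j+A*\nabla^j\Rm$. By induction, $h$ and all the $S_j$ are $O(r^{-\infty})$.

Finally, let $k\ge1$ and suppose $\partial^ih=O(r^{-\infty})$ for $i<k$. The difference $\partial^k\Ric-\nabla^k\Ric$ is a universal expression in $g^{-1}$, in $\nabla^j\Ric$ for $j<k$, and in $\partial^ig$ for $i\le k$. It is affine in $\partial^kg$. Hence
\[
|\partial^k(\Ric-\overline{\Ric})|\le C(k)|\partial^kh|+O(r^{-\infty}).
\]
Apply $\partial^k$ to the equation $\Lie_Xh=h+2(\Ric-\overline{\Ric})-e$. All derivatives of $\bar X$ of positive order are bounded, so
\[
|X\cdot\partial(\partial^kh)|\le C(k)|\partial^kh|+O(r^{-\infty}).
\]
Lemma \ref{ode} gives $\partial^kh=O(r^{-\infty})$. This proves the claim and the theorem. \qed

\section{A priori estimates for expanders}

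We now turn to the ball $\{r\le L_0\}$. By (\ref{sol}), the Bianchi identity, and the evolution equation of $R$ under (\ref{flow}),
\begin{equation}\label{ids}
\dv X=R+\tfrac32,\qquad\Delta X+\Ric(X)=0,\qquad\Delta_XR=-R-2|\Ric|^2 .
\end{equation}
The usual lower bound $R(t)\ge-3/(2t)$ for the flow (\ref{flow}) gives $R\ge-3/2$.

\begin{lemma}{\rm (Curvature bound)}\label{curv}
Every normalized expander satisfies $|\nabla^j\Rm|\le C(j)$ on $\R^3$, and $|X|_g\le C$ on $\{r\le L_0+3\}$.
\end{lemma}

\pf The symmetric part of $\nabla X$ is $\Ric+g/2$. So (\ref{ids}) gives
\[
\Delta_X|X|^2=2|\nabla X|^2+|X|^2\ge2|\Ric|^2+2R+\tfrac32+|X|^2 .
\]
Thus $F=R+\frac32+|X|^2\ge0$ satisfies $\Delta_XF\ge F\ge0$. By Theorem \ref{local}, $F\le C$ on the sphere $\{r=L_0+3\}$. By the maximum principle the same bound holds inside. So $R$ and $|X|$ are bounded in the ball.

The Hamilton--Ivey estimate \cite{Ha2,CXZ} states that for a complete three-dimensional flow defined for all $t>0$,
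\[
R\ge|\nu|\,(\log(t|\nu|)-3)
\]
wherever the least eigenvalue $\nu$ of the curvature operator is negative. At $t=1$ this bounds $|\Rm|$ in the ball. Theorem \ref{local} bounds it outside, and Shi's estimates bound its derivatives. \qed

\smallskip
The next lemma prevents the ball from becoming long or collapsed.

\begin{lemma}{\rm (Diameter bound)}\label{diam}
Let $(g,X)$ be an expander, and let $\Sigma=\{r=L\}$ have area $a$. Then every point inside $\Sigma$ lies within distance $\sqrt{a/\pi}$ of $\Sigma$ in the metric $g'=(|X|^2+\frac14)^{-1}g$.
\end{lemma}

\pf Consider first a branched immersed sphere $\Sigma'$ with mean curvature $H$, Gauss curvature $K_{\Sigma'}$ and unit normal $n$. By the Gauss equation and $R\ge-3/2$,
\[
\dv_{\Sigma'}X=R-\Ric(n,n)+1\ge\tfrac12R+K_{\Sigma'}-\tfrac14H^2+1\ge K_{\Sigma'}+\tfrac14-\tfrac14H^2 .
\]
We have $\int K_{\Sigma'}\ge4\pi$, since branch points only increase this integral. The first variation formula gives
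\[
\int\dv_{\Sigma'}X\le\int|H||X|\le\int\big(\tfrac14+H^2|X|^2\big).
\]
Hence
\begin{equation}\label{sphere}
4\pi\le\int_{\Sigma'}H^2\big(|X|^2+\tfrac14\big).
\end{equation}

Suppose that a point $q$ inside $\Sigma$ has $g'$-distance greater than $D$ from $\Sigma$. The metric $g'$ is complete, because $X$ grows linearly. So there is a smooth function $\psi_0:\R^3\to[0,1]$ with compact support in $\R^3\setminus\{q\}$, such that $\psi_0=1$ on $\Sigma$ and $|d\psi_0|_{g'}\le1/D$.

Remove a small ball about $q$ and the exterior of a large ball, and glue the two boundary spheres together. This gives a manifold $Q\cong S^2\times S^1$, in which $\Sigma$ is homotopically nontrivial. Give $Q$ a metric, still called $g$, which agrees with the original one on a neighborhood $O$ of the support of $\psi_0$. For small $\epsilon>0$ put $\psi=\epsilon+(1-\epsilon)\psi_0$.

In a closed three-manifold with $\pi_2\ne0$, the least area among homotopically nontrivial spheres is attained by a branched minimal immersion \cite{SU,MY}. Let $\Sigma'$ be such a sphere for the metric $\psi^{-2}g$. Comparison with $\Sigma$ gives
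\[
\int_{\Sigma'}\psi^{-2}\,dA_g\le a .
\]
Each point of $Q\setminus O$ is the center of a ball of fixed radius on which $\psi=\epsilon$. If $\Sigma'$ passed through such a point, the monotonicity formula would make this integral at least $C^{-1}\epsilon^{-2}$. So $\Sigma'\subset O$ for small $\epsilon$.

Minimality in $\psi^{-2}g$ means that $|H|=2|\partial_n\psi|/\psi$. By (\ref{sphere}),
\[
4\pi\le4\int_{\Sigma'}\psi^{-2}|d\psi|_{g'}^2\,dA_g\le4a/D^2 .
\]
Thus $D^2\le a/\pi$. \qed

\begin{theorem}{\rm (Compactness)}\label{compact}
Let $(g_k,X_k)$ be expanders over $s_k\to s\in I$. After passing to a subsequence and to equivalent expanders, they converge to an expander over $s$.
\end{theorem}

\pf Normalize the expanders. By Theorem \ref{local} we may assume that $g_k-\bar g_{s_k}$ converges on $\{r\ge L_0\}$ in every Schwartz seminorm.

By Lemmas \ref{curv} and \ref{diam}, the ball $\{r\le L_0+3\}$ has bounded diameter, and all derivatives of the curvature are bounded. The metrics are uniformly noncollapsed near its boundary. So the injectivity radius is bounded below \cite{CGT}. Elliptic estimates for $\Delta X+\Ric(X)=0$ bound all derivatives of $X_k$ on $\{r\le L_0+2\}$.

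By the Cheeger--Gromov compactness theorem \cite{Ha1}, a subsequence converges smoothly to a soliton on a manifold $M_\infty$. The limit of the ends $\{r>L_0\}$ embeds isometrically in $M_\infty$, with compact complement. On the shell $\{L_0+1\le r\le L_0+2\}$ the comparison maps, composed with this embedding, converge smoothly to the identity. Interpolating on the shell, we get diffeomorphisms $\Theta_k:M_\infty\to\R^3$ which are independent of $k$ on $\{r\ge L_0+2\}$ and for which $\Theta_k^*(g_k,X_k)$ converges. Fix a large $k_0$ and pull back by $\Theta_k\circ\Theta_{k_0}^{-1}\in\GG$. \qed

\section{Existence of expanders for polyhedral cones}

By Lemma \ref{approx} iii), Theorem \ref{cone} is a consequence of the following statement.

\begin{theorem}\label{exist}
There is an expander over $s=1$.
\end{theorem}

Let $\MM$ be the space of equivalence classes of expanders, with the quotient topology, and let $\Pi:\MM\to I$ be the projection. The quotient map is open, so $\MM$ is second countable. By Theorem \ref{compact}, $\Pi$ is proper. We need to describe $\MM$ locally and to determine the fiber over $s=0$.

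Fix $\alpha\in(0,1)$. With $\langle x\rangle=(1+r^2)^{1/2}$, put
\[
\mathcal Y_N=\langle x\rangle^{-N}C_b^{\alpha},\qquad
\mathcal X_N=\{u\in\langle x\rangle^{-N}C_b^{2,\alpha}:\ x\cdot\partial u\in\mathcal Y_N\}.
\]

\begin{lemma}\label{linear}
Let $P=a^{ij}\partial_i\partial_j+\frac12x\cdot\partial$ be uniformly elliptic, acting componentwise on vector-valued functions.

\noindent i) If $a,B_0,B_1\in C_b^\infty$ and $N$ is large, then $P+B_1\partial+B_0:\mathcal X_N\to\mathcal Y_N$ is Fredholm of index zero.

\noindent ii) Let $u\in\mathcal X_N$ solve $Pu=b(x,u,\partial u)$, where $a=a(x,u)$ may depend on $u$. Suppose that $a$ and $b$ have bounded derivatives of all orders on the range considered, and that $b(\cdot,0,0)\in\Sw$. If $N$ is large, then $u\in\Sw$, with bounds depending only on these data and on $\|u\|_{\mathcal X_N}$.

The threshold for $N$ depends only on the ellipticity and on finitely many bounds for the coefficients. In ii) it depends only on the ellipticity and the Lipschitz constant of $b$ in $(u,\partial u)$.
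\end{lemma}

\pf i) We use the Schauder theorem for unbounded drifts \cite{Lun,KP}. For $\lambda\ge1$ and $f\in C_b^\alpha$, the equation $(\lambda-P)u=f$ has a unique solution $u\in C_b^{2,\alpha}$, and
\[
\|u\|_{C^{2,\alpha}}+\lambda\|u\|_{L^\infty}\le C\|f\|_{C^\alpha}
\]
with $C$ independent of $\lambda$. By interpolation, $(\lambda-P)^{-1}:C_b^\alpha\to C_b^{1,\alpha}$ has small norm for large $\lambda$. So $P+B_1\partial+B_0-N/2:\mathcal X_0\to\mathcal Y_0$ is invertible for large $N$. Conjugation by $\langle x\rangle^N$ turns the given operator into this one, plus a first order operator whose coefficients decay at infinity. That perturbation is compact.

ii) The function $v=|u|^2$ satisfies $(P+C_0)v\ge-|b(\cdot,0,0)|^2$, where $C_0$ depends on the ellipticity and the Lipschitz constant. Put $m_0=2C_0+4$. For each $m\ge m_0$ we have $(P+C_0)r^{-m}\le-r^{-m}$ outside a ball. If $2N>m_0$, we can compare $v$ there with $Cr^{-m}+\epsilon r^{-m_0}$ and let $\epsilon\to0$. Hence $u=O(r^{-\infty})$. Interior Schauder estimates on balls of radius $1/\langle x\rangle$ show that each derivative of $u$ grows at most polynomially. Interpolation gives $u\in\Sw$. \qed

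\begin{lemma}\label{proper}
Let $p_k\to p$ and $p_k'\to p'$ be expanders with $p_k'=(\vartheta_k)_*p_k$, $\vartheta_k\in\GG$. Then a subsequence of $\vartheta_k-\id$ converges in $\Sw$, and $p,p'$ are equivalent. If $p=p'$, the limit is zero. In particular $\MM$ is Hausdorff.
\end{lemma}

\pf The field $Y_k=\vartheta_k-\id$ satisfies $X_k\cdot\partial Y_k=X_k'(x+Y_k)-X_k(x)$. The right side is at most $C|Y_k|+|X_k'-X_k|$. By Lemma \ref{ode}, $Y_k=O(r^{-\infty})$ uniformly outside a fixed ball. Since $\vartheta_k$ is an isometry from $g_k$ to $g_k'$, its derivatives of positive order are uniformly bounded. So $Y_k$ is bounded in $\Sw$, and bounded sets in $\Sw$ are relatively compact. If $p=p'$, the limit of $Y_k$ vanishes near infinity by Lemma \ref{ode}. An isometry which is the identity on an open set is the identity. \qed

\smallskip
Call an expander \emph{nondegenerate} if every solution $(h,V)\in\Sw\times\Sw$ of the linearized equation $D\EE(h,V)=0$ has the form $(\Lie_Yg,\Lie_YX)$ with $Y\in\Sw$. This property is invariant under $\GG$. Let $\MM^*\subset\MM$ be the set of nondegenerate classes.

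\begin{lemma}{\rm (Local structure)}\label{chart}
Every $p\in\MM$ has arbitrarily small neighborhoods $\mathcal U$ with the following properties, where $s_*=\Pi(p)$.

\noindent i) The closure of $\MM^*$ meets $\mathcal U\cap\Pi^{-1}(s_*)$ at most in $p$.

\noindent ii) For $s\ne s_*$ close to $s_*$, the set $\MM^*\cap\mathcal U\cap\Pi^{-1}(s)$ is finite, and the parity of its cardinality does not depend on $s$. If $p\in\MM^*$, it has exactly one element.
\end{lemma}

\pf Let $p_*=(s_*,g_*,X_*)$ represent $p$. For $s$ near $s_*$ put $g^s=g_*+\bar g_s-\bar g_{s_*}$ and $X^s=X_*+\bar X_s-\bar X_{s_*}$. With the DeTurck field
\[
W(g,g^s)^k=g^{ij}\big(\Gamma(g)_{ij}^k-\Gamma(g^s)_{ij}^k\big),
\]
define
\[
G(s,g,X)=X-X^s-W(g,g^s),\qquad\Phi(s,h)=\EE\big(g^s+h,\,X^s+W(g^s+h,g^s)\big).
\]
The equation $\Phi=0$ has the form treated in Lemma \ref{linear} ii), with $a=(g^s+h)^{-1}$. Fix $N$ large. By Lemma \ref{approx} i), $\Phi$ is real analytic from a neighborhood of $(s_*,0)$ in $I\times\mathcal X_N$ to $\mathcal Y_N$. By Lemma \ref{linear}, $D_h\Phi(s_*,0)$ is Fredholm of index zero. The same lemma shows that near $(s_*,0)$ the zero set $\mathcal Z$ of $\Phi$ consists exactly of the expanders near $p_*$ with $G=0$, and that the topologies of $\mathcal X_N$ and $\Sw$ agree on it.

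\smallskip
\emph{The set $\mathcal Z$ is a chart for $\MM$.} Given an expander $(s,g,X)$ near $p_*$, we look for $\vartheta=\id+Y$ with $G(s,\vartheta_*g,\vartheta_*X)=0$. Composed with $\vartheta$, this equation reads
\[
\mathcal T(Y):=\Delta_{g,g^s}\vartheta+X\cdot\partial\vartheta-X^s\circ\vartheta=0,
\]
where $\Delta_{g,g^s}\vartheta$ is the tension field. The map $\mathcal T:\mathcal X_N\to\mathcal Y_N$ is $C^1$ and depends continuously on $(s,g,X)$. At $p_*$ its derivative at $Y=0$ is
\[
Y\mapsto\Delta Y+\nabla_XY+\Ric(Y)-\nabla_YX .
\]
By (\ref{sol}), an element of the kernel satisfies $\Delta_X|Y|^2=2|\nabla Y|^2+|Y|^2$, so it vanishes by the maximum principle. By Lemma \ref{linear} i) the derivative is invertible.

The implicit function theorem gives a unique small solution $Y$. By Lemma \ref{linear} ii) it lies in $\Sw$ and depends continuously on the expander. We obtain a continuous retraction of a neighborhood of $p_*$ onto a neighborhood of $p_*$ in $\mathcal Z$, and it moves points along their orbits. Hence $\mathcal Z\to\MM$ is open near $p_*$.

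This map is also injective near $p_*$. Otherwise there are distinct $p_k,p_k'\in\mathcal Z$ tending to $p_*$ with $p_k'=(\vartheta_k)_*p_k$. By Lemma \ref{proper}, $\vartheta_k\to\id$ along a subsequence. Both $\vartheta_k-\id$ and $0$ solve $\mathcal T=0$ for $p_k$, which contradicts uniqueness.

\smallskip
\emph{Nondegeneracy in the chart.} At a point of $\mathcal Z$ near $p_*$ we have $DG(\Lie_Yg,\Lie_YX)=-D\mathcal T(0)Y$. This operator is invertible by continuity, and it is a bijection of $\Sw$ by Lemma \ref{linear} ii). So each solution of $D\EE(h,V)=0$ differs by a unique pair $(\Lie_Yg,\Lie_YX)$ from one with $DG(h,V)=0$. The latter solutions correspond to the kernel of $D_h\Phi$, which lies in $\Sw$. Thus the point is nondegenerate exactly when $D_h\Phi$ is invertible.

\smallskip
\emph{Counting.} The Lyapunov--Schmidt reduction identifies $\mathcal Z$ near $p_*$ with the zero set of a real analytic germ $f:(\R\times\R^n,(s_*,0))\to(\R^n,0)$. Nondegenerate points are those where $J=\det\partial_yf(s,y)\ne0$.

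Complexify $f$. Let $\mathcal C$ be the union of the irreducible components of the germ $\{f=0\}$ on which $J$ is not identically zero. By the implicit function theorem each of them is a curve on which $s$ is not constant. So in a small neighborhood $J$ vanishes on $\mathcal C$ at most at $(s_*,0)$, and $s:\mathcal C\to\mathbb C$ is a branched cover of some degree $m\ge0$ whose fiber over $s_*$ contains no other point. This gives i).

For $s\ne s_*$ close to $s_*$ there are exactly $m$ complex zeros with $J\ne0$, and they tend to $(s_*,0)$ as $s\to s_*$. For real $s$ the nonreal ones come in conjugate pairs. So the number of real ones is congruent to $m$ modulo $2$. If $p$ is nondegenerate, then $n=0$ and $m=1$. \qed

\begin{lemma}\label{flat}
The fiber $\Pi^{-1}(0)$ consists only of the class of $(\delta,x/2)$, and this class is nondegenerate.
\end{lemma}

\pf Let $(g,X)$ be a normalized expander over $0$, so that $g-\delta\in\Sw$. By (\ref{ids}) and $|\Ric|^2\ge R^2/3$,
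\[
\Delta_XR+\tfrac23R\dv X\le0 .
\]
Put $u=\max\{-R,0\}$. Multiply by $(u+\epsilon)^{1/2}-\epsilon^{1/2}$, integrate, and let $\epsilon\to0$. In the limit the terms containing $X$ add up to the integral of $\frac23\dv(u^{3/2}X)$, which is zero. What remains is
\[
\int_{\{u>0\}}u^{-1/2}|\nabla u|^2\le0 .
\]
So $u=0$, that is, $R\ge0$.

The metric is asymptotically flat with mass zero. By the rigidity case of the positive mass theorem \cite{SY} it is isometric to Euclidean space. On $\{r\ge L_1\}$ equation (\ref{sol}) becomes $x\cdot\partial g=0$, so $g=\delta$ there. The isometry is therefore a rigid motion on this set, and we may take it to be the identity there. It sends $X$ to a field $X'$ with $\Lie_{X'}\delta=\delta$. Such a field is affine, hence equal to $x/2$.

At $(\delta,x/2)$ we have $D_h\Phi=\Delta+\frac12x\cdot\partial$. This is injective on decaying functions by the maximum principle. \qed

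\smallskip
\noindent\textbf{Proof of Theorem \ref{exist}:} Fix $s_*\in I$. By properness and Lemma \ref{chart} i), the closure of $\MM^*$ meets $\Pi^{-1}(s_*)$ in a finite set. Take disjoint neighborhoods of its points as in Lemma \ref{chart}. By properness they contain $\MM^*\cap\Pi^{-1}(s)$ for all $s$ near $s_*$. So on a punctured neighborhood of $s_*$ the cardinality of $\MM^*\cap\Pi^{-1}(s)$ is finite and has constant parity.

Call this parity $d(s_*)$. The function $d$ is locally constant on $I$, and $d(0)=1$ by Lemma \ref{flat}. Hence $d(1)=1$, and there are expanders over a sequence $s_k\to1$. Theorem \ref{compact} gives an expander over $1$. \qed

\section{Ricci flow from polyhedral manifolds}

\noindent\textbf{Proof of Theorem \ref{main}:} The vertex charts of Section 2, the cylindrical coordinates (\ref{edge}) along the open edges, and the flat charts of $M\setminus K$ form a smooth atlas of $M$. In it $g_P$ is uniformly equivalent to a smooth metric.

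\smallskip
\emph{Step 1: an approximate flow.} If $(g,X)$ solves (\ref{sol}) on $\R^3$ and $Z=X-x/2$, then the pair $g(x/\sqrt t)$, $t^{-1/2}Z(x/\sqrt t)$ solves
\begin{equation}\label{mod}
\partial_tg=-2\Ric(g)+\Lie_Zg .
\end{equation}
Near each vertex we use the solution of (\ref{mod}) given in this way by Theorem \ref{exist}. Along each edge we use the one given by (\ref{model}). On $M\setminus K$ we use $(g_P,0)$.

By Lemma \ref{approx} iii), any two of these differ by $O(t^\infty)$, with all derivatives, on compact subsets of their common domain. Here the neighborhoods of the vertices are taken disjoint, and those of the edges are taken disjoint and inside the sets $\{\varrho<\kappa z\}$. Patch the solutions with a partition of unity. We obtain $(\tilde g(t),\tilde Z(t))$ on $M$ with $\tilde g$ uniformly equivalent to $g_P$. In a fixed finite atlas,
\[
|\partial^k\tilde g|\le C(k)t^{-k/2},\qquad|\partial^k\tilde Z|\le C(k)t^{-(k+1)/2},\qquad|\partial_t\tilde g|\le C/t .
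\]
The error $\tilde e=\partial_t\tilde g+2\Ric(\tilde g)-\Lie_{\tilde Z}\tilde g$ is $O(t^\infty)$ with all derivatives.

\smallskip
\emph{Step 2: an exact flow.} For small $\tau>0$, solve the strictly parabolic system
\begin{equation}\label{rdt}
\partial_t\hat g=-2\Ric(\hat g)+\Lie_V\hat g,\qquad V=\tilde Z+W(\hat g,\tilde g),
\end{equation}
with $\hat g(\tau)=\tilde g(\tau)$. Put $h=\hat g-\tilde g$, and take norms in $\tilde g$. As long as $|h|\le\epsilon$,
\[
|\partial_th-\hat g^{ab}\tilde\nabla_a\tilde\nabla_bh|\le C\big(|\tilde\nabla h|^2+t^{-1/2}|\tilde\nabla h|+t^{-1}|h|\big)+|\tilde e| .
\]
For a fixed small $\epsilon$ this gives
\[
(\partial_t-\hat g^{ab}\tilde\nabla_a\tilde\nabla_b)|h|^2\le C_0t^{-1}|h|^2+t|\tilde e|^2 .
\]
By the maximum principle, $|h|^2\le C(N)t^N$ for every $N>C_0$, uniformly in $\tau$. So $|h|<\epsilon$ persists up to a time $T>0$ independent of $\tau$.

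The interior estimates for the Ricci--DeTurck flow \cite{Sh,Si1}, applied at scale $\sqrt t$, bound all derivatives of $h$ and extend the solution up to $T$. Letting $\tau\to0$ along a subsequence, we get a solution of (\ref{rdt}) on $(0,T]$. By interpolation, $\hat g-\tilde g=O(t^\infty)$ with all derivatives.

Let $\xi_t$ be the flow of $-V$ with $\xi_T=\id$. Put $g(t)=\xi_t^*\hat g(t)$ and $\Psi_t=\xi_t^{-1}$. Then $g(t)$ is a Ricci flow. The bounds for $\tilde g$ give i) and the first part of ii).

On compact subsets of $M\setminus K$ the field $V$ is $O(t^\infty)$ with all derivatives. So the flow $\xi_t^0:M\setminus K\to M$ of $-V$, starting from the inclusion at $t=0$, is well defined and is an embedding. The map $\Psi_0=\xi_t^{-1}\circ\xi_t^0$ does not depend on $t$. Since $\Psi_0^*g(t)=(\xi_t^0)^*\hat g(t)\to g_P$, we obtain iii).

\smallskip
\emph{Step 3: convergence of distances.} Let $d_t$ and $d_P$ be the distance functions of $\hat g(t)$ and $g_P$. The $d_t$ are uniformly Lipschitz with respect to $d_P$, so pointwise convergence suffices. A path between two points of $M\setminus K$ can be pushed off $K$ with an arbitrarily small increase of length. Hence $\limsup d_t\le d_P$.

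For the converse, fix $\epsilon>0$. There is a $(1+\epsilon)$-Lipschitz map $\pi_\epsilon$ of $(M,d_P)$ to itself, within $\epsilon$ of the identity, which is constant near each vertex and depends only on $z$ near each edge. To construct it, first collapse very thin tubes radially onto the edges, interpolating to the identity inside small balls about the vertices. Then collapse these balls radially onto the vertices. In both steps, compensate by a slight radial stretching in a much larger neighborhood.

Let $f=d_P(y,\pi_\epsilon(\cdot))$. Away from $K$ we have $\hat g(t)\to g_P$ uniformly. Near the edges and away from the vertices, $|dz|_{\hat g(t)}\to1$ uniformly by (\ref{model}). So $f$ is $(1+2\epsilon)$-Lipschitz for $d_t$ when $t$ is small. This gives
\[
d_P(y,y')\le(1+2\epsilon)\,d_t(y,y')+2\epsilon .
\]
Hence $\liminf d_t\ge d_P$, and the proof is complete. \qed

\smallskip
\noindent\textbf{Remarks:} The two-dimensional factor of (\ref{model}) has total Gauss curvature $2\pi(1-\beta)$. At a vertex, the scalar curvature density of the expander differs from that of the edge models on the sets $\{\varrho\le\kappa z\}$ by a rapidly decaying function. After rescaling, this difference contributes $O(\sqrt t)$. Writing $|e|$ for the length of an edge, we find
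\[
\int_MR\,dV_{g(t)}=2\sum_e(2\pi-2\pi\beta_e)\,|e|+O(\sqrt t).
\]
Thus the Regge action of $g_P$ is the initial rate at which the flow loses volume.

\end{document}
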